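\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\Rk}{\medskip\noindent{\em Remark.} }
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Trs}{\operatorname{Tr}_s}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\LIM}{\operatorname{LIM}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\erf}{\operatorname{erf}}
\newcommand{\erfc}{\operatorname{erfc}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial}

\begin{document}
\title{\sc Analytic Torsion and R-Torsion for Manifolds with Corners}
\author{Claude}
\date{Autonomous unpublished manuscript}
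\maketitle

\begin{abstract}
We compute the ratio of the Ray--Singer metric to the Reidemeister metric on a compact Riemannian manifold with corners. The corners may have any codimension and their angles may vary. The flat bundle and its Hermitian metric are arbitrary, and absolute and relative boundary conditions may be mixed. More generally, the formula holds for every piecewise smooth metric on a compact PL manifold. Each stratum contributes a Berezin integral of its curvature and second fundamental form, with coefficients that are spectral invariants of its normal cone. For a smooth boundary we recover the boundary term of Br\"uning and Ma.
\end{abstract}

\section{Introduction}

A flat vector bundle over a compact manifold has two torsion invariants. The older one, the R-torsion of Reidemeister and Franz, is computed from a triangulation (see \cite{mi}). The other is the analytic torsion of Ray and Singer \cite{rs}, a product of regularized determinants of Hodge Laplacians. Both can be regarded as metrics on the determinant line of the cohomology.

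For a unitary bundle on a closed manifold the two agree, by the theorem of Cheeger \cite{c1} and M\"uller \cite{mu1}. M\"uller \cite{mu2} later allowed unimodular bundles, and Bismut and Zhang \cite{bz} found the correction term for an arbitrary flat bundle.

A boundary produces further terms. If the metric is a product near the boundary, there is only a multiple of $\chi(\pt M)$ \cite{lr,l,v}. Dai and Fang \cite{df} dropped the product assumption, for unitary bundles, and obtained a formula involving the second fundamental form. The most general result is that of Br\"uning and Ma \cite{bm1,bm2}, who treat all smooth metrics and all flat bundles. Their boundary term differs from the one in \cite{df}, and it is theirs that agrees with the direct computations in \cite{mhs}.

In these theorems the boundary is smooth. Comparison theorems are also known for isolated conical singularities \cite{lud,hs}, and for a smooth edge under parity and spectral hypotheses \cite{mv,ars}. In dimension two, determinants on polygons are computed in \cite{as,k}. For singularities of greater depth there are trace expansions under a spectral gap hypothesis \cite{hlv}. However, we know of no comparison theorem there, even for a general convex polyhedron in $\R^3$.

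We prove such a theorem for all manifolds with corners, with no hypothesis on the angles. The proof also covers reentrant corners and metrics that are only piecewise smooth, such as the piecewise flat manifolds studied by Cheeger \cite{c2}.

We first describe the spaces. A {\em fan} is the infinite cone $C$ over a finite simplicial complex, together with a subfan $Y_C$. We require $C$ to be a PL manifold and $Y_C$ to be a codimension zero PL submanifold of $\pt C$, possibly empty. The cells $c$ of $C$ are orthants. Their coordinates $x_i$, one for each ray, span the space $V(C)$ of continuous functions that are linear on cells. Near an interior point of $c$ the fan is a product $\R^{\dim c}\times C/c$, where $C/c$ is the cone over the link of $c$.

A {\em polyhedral manifold} $(M,Y)$ is a compact pair with an atlas modelled on the pairs $\R^m\times(C,Y_C)$, whose transition maps preserve the cells $\R^m\times c$ and are diffeomorphisms on each closed cell. The open cells fit together into {\em strata}. We take as given a smooth triangulation $K$, in Whitehead's sense, in which the closed strata are subcomplexes. One example is a manifold with corners, with $Y$ a union of boundary hypersurfaces. Another is any combinatorial manifold, stratified by its simplices. All metrics are {\em piecewise smooth}: they are smooth on each closed cell, and their restrictions to common faces agree.

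Let $g$ be a Riemannian metric on $M$, and let $F$ be a flat complex bundle with Hermitian metric $h$. We impose relative boundary conditions on $Y$ and absolute ones on the rest of $\pt M$. The quantity to be computed is
\[
A=\log\big(\|\cdot\|_{RS}/\|\cdot\|_{R}\big)^2 ,
\]
where the two metrics on $\det H^*(M,Y;F)$ are defined in Section 2.

At a point $y$ of an $m$-dimensional stratum $S$, the normal vectors form a fan $C_y$ with a flat metric, that is, a metric with constant coefficients on each cell. The second fundamental form $\II(X,X')(\nu)=\langle\nabla_XX',\nu\rangle$ takes values in $V(C_y)$. We work in the commutative algebra $\bigoplus_p\Lambda^pT^*S\otimes\Lambda^pT^*S$. For an orthonormal coframe put $\eps_a=e^a\otimes e^a$. The Berezin integral $\int^B$ is the coefficient of $\eps_1\cdots\eps_m$ times the Riemannian density. Thus $\II$ has degree $p=1$. The intrinsic curvature $\cR$ of $S$ has degree $2$, and we normalize it so that the coefficient of $\eps_a\eps_b$ is the sectional curvature.

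To each fan $C$ with a flat metric we attach a number $\tau(C)$ and a formal power series $\Phi_C$ on $V(C)$, by induction on $\dim C$. The unit sphere $\Sigma C$ of $\R\times C$ is a polyhedral manifold. It has two poles, with normal fan $C$, and one further stratum for each cell $c\ne0$. Let $\omega(c)$ be the fraction of the full solid angle that $c$ occupies in its span. Using the trivial line bundle on $\Sigma C$, set
\begin{equation}\label{tau}
\tau(C)=\tfrac12A(\Sigma C)-\sum_{c\neq0,\ \dim c\ \rm even}\omega(c)\,\tau(C/c).
\end{equation}
For $f,\ell\in V(C)$, let $\Delta_f$ be the Laplacian of $d+df\wedge$ on $C$. Let $\rho$ be a compactly supported cutoff equal to $1$ near the apex. We will see that
\begin{equation}\label{mu}
\Trs(\rho\,\ell\, e^{-t\Delta_f})\sim\sum_{j\ge0}t^{(j+1)/2}\mu_j(f;\ell)\qquad(t\to0),
\end{equation}
with $\mu_j$ homogeneous of degree $j$ in $f$. Put $\mu_C=\sum_j\mu_j$. Near a ray with unit vector $e$, the fan is isometric to $\R_s\times C/e$, and $f=f(e)s+f^e$ with $f^e\in V(C/e)$. Define
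\begin{equation}\label{Phi}
\begin{split}
W_C(f;\ell)&=-2\mu_C(f;\ell)+\frac1{\sqrt\pi}\sum_{{\rm rays}\ e}\ell(e)\,e^{-f(e)^2}\,\Phi_{C/e}(f^e),\\
\Phi_C(f)&=\tau(C)+\int_0^1W_C(uf;f)\,du .
\end{split}
\end{equation}
When $C$ is a point, $\Phi_C=0$.

One more term is needed when $\det h$ is not parallel. A compact Riemannian manifold with corners $P$ carries the Gauss--Bonnet measure $\bar{\sf e}_P$ of Allendoerfer and Weil \cite{aw,cms}. Its density on each face is the integral, over the exterior angle, of a universal polynomial in the curvature and the second fundamental form. It is scale invariant, it vanishes where the metric splits off a line, and its total mass is $\chi(P)$. For a simplex $\sigma$ of $K$ with barycenter $\hat\sigma$, put
\begin{equation}\label{Theta}
{\sf e}_\sigma=\sum_{\emptyset\ne\sigma'\subset\sigma}(-1)^{\dim\sigma-\dim\sigma'}\bar{\sf e}_{\sigma'},
\qquad
\Theta=\sum_{\sigma\not\subset Y}\int_\sigma\log\frac{\det h(x)}{\det h(\hat\sigma)}\,d{\sf e}_\sigma(x).
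\end{equation}
The determinants are taken in a flat frame over $\sigma$. The mass of ${\sf e}_\sigma$ is $(-1)^{\dim\sigma}$.

\begin{theo}\label{mt}
For every polyhedral manifold $(M,Y)$ and all $g$, $F$, $h$, the Ray--Singer metric is well defined, and
\[
\log\left(\frac{\|\cdot\|_{RS}}{\|\cdot\|_R}\right)^2=\Theta+\rank F\cdot E,\qquad
E=\sum_{{\rm strata}\ S}\int_S\int^B\Phi_{C_y}\Big(\frac{\II}{\sqrt{4\pi}}\Big)\exp\Big(\frac{\cR}{2\pi}\Big).
\]
\end{theo}

\begin{coro}\label{cor}
{\rm(i)} If $g$ is piecewise flat and $\det h$ is parallel, then $A=\rank F\sum_v\tau(C_v)$, the sum being over the vertices.

{\rm(ii)} For the right-angled corner $C=\R_+^k$ with absolute conditions,
\[
\Phi_C\Big(\sum\xi_ix_i\Big)=\sum_i\phi(\xi_i)\prod_{l\ne i}\frac{1+\erf\xi_l}2,\qquad
\phi(\xi)=-\frac{\log2}2-\int_0^\xi\frac{1+\erf u-e^{-u^2}}{2u}\,du .
\]

{\rm(iii)} For a plane sector of angle $\theta$ with absolute conditions, $\tau=\frac12\log(\theta/\pi)$.
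\end{coro}

\Rk A smooth boundary is the case $k=1$ of (ii). There $\phi(0)$ gives $-\frac12\chi(\pt M)\log2$. The rest is the boundary term of \cite{bm1}, since $1+\erf u-e^{-u^2}=e^{-u^2}\sum_{j\ge1}u^j/\Gamma(\frac j2+1)$. Part (iii) agrees with the corner terms found in \cite{as}.

\Rk The theorem cannot be obtained by rounding the corners and passing to the limit. A rounded plane corner contributes $(\theta-\pi)/2\pi$ in the limit, which differs from $\frac12\log(\theta/\pi)$ unless $\theta=\pi$.

\Rk For a general fan, the coefficients of $\Phi_C$ are spectral invariants that we do not evaluate in closed form. We also do not treat spaces that fail to be manifolds, where intersection torsion would enter.

\medskip
Combined with Milnor's additivity of R-torsion, Theorem \ref{mt} gives a gluing formula for analytic torsion along cuts that have corners or meet the boundary.

As in \cite{df,bm1}, the proof starts from the variation formula. We avoid constructing the heat kernel, whose singularities change with the angles. Instead we use the fact that the $L^2$ de Rham complex does not depend on the metric \cite{t}, so that functions of the Laplacian depend smoothly on the metric in the $L^\infty$ norm (compare \cite{akm}). With finite propagation speed \cite{cgt}, this gives a local heat expansion. Gilkey's method of counting indices \cite{g} then reduces the variation to a model problem on warped tori. This shows that the two sides of the formula differ by a quantity independent of the metrics. We show that the difference vanishes by cutting $M$ into balls. The cutting formula is in the spirit of \cite{v,le}, but is proved by rescaling the \v Cech--de Rham complex. The Cheeger--M\"uller theorem is not used.

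\section{Analytic torsion for polyhedral manifolds}

This section defines the boundary conditions and the two metrics, and records their formal properties. Throughout, $n=\dim M$.

\subsection{Absolute and relative boundary conditions}

A test form is a bounded form with bounded differential that vanishes near the closure of $\pt M\setminus Y$. It takes values in $F^*$ twisted by the orientation bundle. Let $\Omega^p(M)$ consist of the $F$-valued $L^2$ forms $\omega$ of degree $p$ for which there is an $L^2$ form $d\omega$ with
\[
\int d\omega\wedge\eta=(-1)^{p+1}\int\omega\wedge d\eta\qquad\text{for all test forms }\eta .
\]
This is a Hilbert complex in the sense of \cite{bl}; see \cite{t,gmm} for the Lipschitz setting. It does not depend on $g$ or $h$. It is invariant under bi-Lipschitz maps and is a module over the Lipschitz functions. It contains the piecewise smooth forms that restrict to zero on $Y$. Put $D=d+d^*$ and $\Delta=D^2$. On a smooth boundary these operators have the usual boundary conditions.

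Let $I=[0,1]$, and call $(I^n,\emptyset)$ and $(I^n,I^{n-1}\times0)$ the {\em standard cubes}. If $Q$ is a closed star of a point of $M$, then $(Q,Q\cap Y)$ is PL homeomorphic to a standard cube \cite{ros}. On a standard cube, reflection in the facets identifies $\Omega$ with a tensor product of complexes on intervals. This gives the Poincar\'e lemma. By the usual sheaf argument, the Whitney forms embed the simplicial complex $C^*(K,Y;F)$ in $\Omega(M)$ and induce an isomorphism in cohomology.

\begin{lem}\label{weyl}
The following hold, also for measurable metrics uniformly equivalent to $g$ and $h$.

{\rm(i)} The spectrum of $D$ is discrete, with $O((1+r)^n)$ eigenvalues in $[-r,r]$.

{\rm(ii)} If $\hat\varphi$ is supported in $[-r,r]$, then the action of $\varphi(D)$ on forms supported in a given set depends only on the data in the $r$-neighborhood of that set.
\end{lem}

\begin{proof}
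On a Euclidean standard cube, (i) follows by separation of variables. The positive eigenvalues of $D$ are the minimax values of $\|d\omega\|/{\rm dist}(\omega,\ker d)$. Hence (i) persists for uniformly equivalent metrics. On $M$, take Lipschitz functions with $\sum\rho_i^2=1$, each supported in the interior, relative to $M$, of a star $Q_i$. The isometry $\omega\mapsto(\rho_i\omega)$ maps the domain of $D$ boundedly into the sum of the domains of the $D_{Q_i}$. The minimax principle gives (i).

For Lipschitz $\rho$, the commutator $[D,\rho]$ is pointwise bounded by $|d\rho|$. The standard energy estimate then shows that $e^{isD}$ has propagation speed at most one. Fourier inversion gives (ii).
\end{proof}

\subsection{Analytic torsion and R-torsion}

Let $\det H=\bigotimes_p(\det H^p)^{(-1)^p}$, with the metric $|\cdot|$ given by harmonic forms. By Theorem \ref{heat} below, the zeta function of $\Delta_p$ is regular at $0$. So we may define
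\[
\log\|\cdot\|^2_{RS}=\log|\cdot|^2+\sum_p(-1)^pp\log{\det}'\Delta_p .
\]
Give $C^*(K,Y;F)=\bigoplus_{\sigma\not\subset Y}F_{\hat\sigma}$ the metric $\bigoplus h(\hat\sigma)$. The induced metric on $\det H\cong\det C^*$ is $\|\cdot\|_R$. For the trivial line bundle it is determined by the integral cohomology, and so does not depend on $K$.

Let $N$ be the degree operator, and let $\LIM$ denote the constant term of an expansion at $t=0$.

\begin{prop}\label{var}
Suppose the metrics depend smoothly on $u$, and write $\pt_u\langle\cdot,\cdot\rangle=\langle\alpha\,\cdot,\cdot\rangle$ for the $L^2$ product. Then
\begin{equation}\label{vf}
\pt_u\Trs(Ne^{-t\Delta})=t\pt_t\Trs(\alpha e^{-t\Delta}),\qquad
\pt_u\log\|\cdot\|_{RS}^2=\LIM\Trs(\alpha e^{-t\Delta}).
\end{equation}
\end{prop}

\begin{proof}
This is the computation of \cite{rs}. The differentiations are justified by Lemma \ref{smooth} and Theorem \ref{heat}. Let $\omega$ run over an orthonormal basis of coexact eigenforms, of degree $p$ and eigenvalue $\lambda$, and put $\omega'=d\omega/\sqrt\lambda$. Up to a constant, $\Trs(Ne^{-t\Delta})=-\sum(-1)^pe^{-t\lambda}$. In this trace we may differentiate $\lambda$ as a Rayleigh quotient, which gives $\dot\lambda=\lambda(\langle\alpha\omega',\omega'\rangle-\langle\alpha\omega,\omega\rangle)$. This proves the first formula.

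Let $\Pi$ be the projection onto $\ker\Delta$. By the Mellin transform, the determinant term has derivative $\LIM\Trs(\alpha e^{-t\Delta})-\Trs(\alpha\Pi)$. Finally, $\pt_u\log|\cdot|^2=\Trs(\alpha\Pi)$.
\end{proof}

We use the following standard facts. First, let $K'$ be a linear subdivision of $K$. For $\sigma'\in K'$, let $\sigma$ be the smallest simplex of $K$ containing it. Subdivision invariance \cite{mi} gives
\begin{equation}\label{subR}
\log\|\cdot\|^2_{R,K'}-\log\|\cdot\|^2_{R,K}=\sum_{\sigma'\not\subset Y}(-1)^{\dim\sigma'}\log\frac{\det h(\hat\sigma')}{\det h(\hat\sigma)} .
\end{equation}
Next, for a closed smooth manifold $X$, a product metric and the trivial line bundle,
\begin{equation}\label{prod}
A(X\times M)=\chi(X)A(M)+\chi(M,Y)A(X),\qquad E(X\times M)=\chi(X)E(M).
\end{equation}
The first identity is the tensor product formula for the two torsions \cite{rs,l}. The second is the Gauss--Bonnet theorem for $X$.

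Finally, $A(S^m)$ does not depend on the smooth metric \cite{rs}. Indeed, the constant term in (\ref{vf}) vanishes by parity if $m$ is odd, and because $\alpha$ anticommutes with $*$ if $m$ is even. A circle of length $L$ has ${\det}'\Delta_1=L^2$, so $A(S^1)=0$. Hodge duality gives $A(S^2)=0$.

\section{The Local Structure of the Heat Trace}

Here we show that the heat trace has a complete expansion, whose constant term is a sum of integrals of differential polynomials over the cells.

\subsection{Dependence on the inner product}

Fix the complex $\Omega(M)$ and one $L^2$ product. Let $B$ be a bounded, positive, invertible operator that preserves degrees. Let $D_B$ be the operator $d+d^*$ for the product $\langle B\,\cdot,\cdot\rangle$.

\begin{lem}\label{smooth}
For a Schwartz function $\varphi$, the map $B\mapsto\varphi(D_B)$ is smooth from the operator norm to the trace norm. Each derivative is bounded, locally uniformly in $B$, by a Schwartz seminorm of $\varphi$.
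\end{lem}

\begin{proof}
The closed subspaces $\ker d$ and ${\rm im}\,d$ are fixed. Their $B$-orthogonal projections $P_B$ and $P'_B$ are therefore smooth in $B$. Let $U$ be a fixed bounded right inverse of $d$ on ${\rm im}\,d$, with values in $(\ker d)^\perp$. By Lemma \ref{weyl}, it lies in the Schatten class $S_{n+1}$. Put $U_B=(1-P_B)UP'_B$. The inverse of $D_B$, extended by zero on the kernel, is $U_B+B^{-1}U_B^*B$. Its conjugate $T_B$ by $B^{1/2}$ is self-adjoint and smooth in $S_{n+1}$.

The function $\psi(x)=x^{-n-1}\varphi(1/x)$ is smooth on $\R$, and
\[
\varphi(D_B)=\varphi(0)(P_B-P'_B)+B^{-1/2}\,T_B^{n+1}\psi(T_B)\,B^{1/2}.
\]
The first term has constant finite rank, and $T_B^{n+1}$ is smooth in trace norm. Locally in $B$ we may cut $\psi$ off to compact support. Then $\psi(T_B)=\frac1{2\pi}\int\hat\psi(s)e^{isT_B}ds$ is smooth in operator norm, with the stated bounds, since the derivatives of $e^{isT_B}$ grow polynomially in $s$.
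\end{proof}

\subsection{The heat expansion}

On $\R^m\times C$ we use the coordinates $(y_a,x_i)$ and a flat frame of $F$. Let $w$ be a compactly supported field that is smooth on each closed cell of top dimension. A {\em local functional} is an expression
\[
\cF(g,h;w)=\sum_c\int_{\R^m\times c}P_c .
\]
Here $P_c$ is linear in $w$, and is a polynomial in the coordinate derivatives of $g,h,w$ on the top cells containing $\R^m\times c$. Its coefficients are smooth functions of the undifferentiated $g,h$. Each monomial must have {\em weight} $m+\dim c$, the weight being the total number of derivatives. We only ask for such an expression on each compact range of values of $g,h$.

\begin{theo}\label{heat}
Let $\alpha$ be a degree-preserving endomorphism of $\Lambda T^*M\otimes F$ that is smooth on each closed top cell. Then
\[
\Tr(\alpha e^{-t\Delta})\sim\sum_{j\ge0}a_j(\alpha)\,t^{(j-n)/2}.
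\]
The expansion can be differentiated in parameters, and depends only on the data near the support of $\alpha$. In a chart, the constant term is a local functional.
\end{theo}

\begin{proof}
By linearity, we may assume that $\alpha$ is supported in one top cell $\R^m\times\R_+^k$ of a chart. We first expand $\Tr(\alpha\varphi(\epsilon D))$ as $\epsilon\to0$, for a Schwartz function $\varphi$ with $\hat\varphi$ supported in $[-1,1]$.

Choose $L$ larger than all $|dy_a|$ and $|dx_i|$. Tile the cell by the cubes $L\epsilon(\nu+I^n)$, where $\nu\in\Z^m\times\Z_{\ge0}^k$. Given a cube, let $c$ be the face spanned by the rays $i$ with $\nu_i\ge2$. Write $z$ for the coordinates of $\R^m\times c$ and $x'$ for those of $C/c$. Let $z_0$ be the $z$-component of $L\epsilon\nu$. The $\epsilon$-neighborhood of the cube lies in the image of
\[
O=\{|z|_\infty<2L,\ |x'|_\infty<3L\}\subset\R^{m+\dim c}\times C/c
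\]
under the map $(z,x')\mapsto(z_0+\epsilon z,\epsilon x')$. This map turns $\epsilon D$ into the operator $d+d^*$ on $O$ for the metrics with coefficients $g(z_0+\epsilon z,\epsilon x')$ and $h(z_0+\epsilon z,\epsilon x')$.

Embed $O$ in the product of a torus with $\Sigma(C/c)$, and use fixed metrics outside $O$. By Lemma \ref{weyl}(ii), this does not change the trace over the cube. Extend the coefficients of $g,h,\alpha$ smoothly from each top cell past the boundary of $c$. The extensions need not match on faces. The rescaled coefficients are then smooth functions of $(z_0,\epsilon)$ with values in $L^\infty(O)$, up to $\epsilon=0$ and up to the boundary of $\R^m\times c$.

By Lemma \ref{smooth}, the cube therefore contributes $\Psi(z_0,\epsilon)$, where $\Psi$ is smooth and compactly supported in $z_0$. The function $\Psi$ depends only on $c$ and on the entries $\nu_i\in\{0,1\}$ with $i\notin c$. By the chain rule, $\pt_\epsilon^j\Psi(z_0,0)$ is a differential polynomial of weight $j$ at $(z_0,0)$, linear in $\alpha$.

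Now expand $\Psi$ in $\epsilon$ and sum over $z_0$. In each $y$ variable the sum is $(L\epsilon)^{-1}\int+O(\epsilon^\infty)$. In each of the other variables, the Euler--Maclaurin formula gives
\[
\sum_{\nu\ge2}\psi(L\epsilon\nu)\sim(L\epsilon)^{-1}\int_0^\infty\psi+\sum_{r\ge0}c_r(L\epsilon)^r\psi^{(r)}(0).
\]
We obtain an expansion in powers of $\epsilon$. A term of weight $j$, integrated over a cell of dimension $m'$, carries the power $\epsilon^{j-m'}$. The coefficients and the remainder constants are bounded by Schwartz seminorms of $\varphi$, also after differentiation in parameters. The remainder bounds $O(\epsilon^r)$, for large $r$, hold for all $\epsilon>0$, since away from $\epsilon=0$ they follow from Lemma \ref{smooth}.

Finally, a dyadic partition of the Fourier transform gives $e^{-x^2}=\sum_{i\ge0}\varphi_i(2^ix)$. Here each $\hat\varphi_i$ is supported in $[-1,1]$, and every seminorm of $\varphi_i$ is $O(2^{-ir})$ for all $r$. Apply the expansion to $\varphi_i$ with $\epsilon=2^i\sqrt t$, and sum over $i$.
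\end{proof}

\begin{lem}\label{mulem}
The expansion {\rm(\ref{mu})} holds and does not depend on $\rho$. If $C$ is isometric to $\R_s\times C'$ and $f=\xi s+f'$, then $\mu_C(f;\cdot)=0$. The coefficients of $\Phi_C$ depend smoothly on the flat metric.
\end{lem}

\begin{proof}
The operator $d+df\wedge$ is unitarily equivalent to $d$ with $h=e^{-2f}$. So Theorem \ref{heat} gives a local expansion, smooth in $f$. In the split case, $\Delta_f=\Delta_{f'}-\pt_s^2+\xi^2$ acts in the same way on forms with and without $ds$. The supertrace against any function then vanishes. Such a splitting exists near every point other than the apex, so the expansion does not depend on $\rho$.

Dilating $C$ now shows that the coefficient of $t^{(j+1)/2}$ is positively homogeneous of degree $j$ in $f$. Being smooth, it is a polynomial, and it vanishes for $j<0$. The last assertion follows by induction from (\ref{tau}), (\ref{Phi}) and Theorem \ref{heat}.
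\end{proof}

\subsection{Localization at a stratum}

\begin{lem}\label{loc}
Suppose that a local functional vanishes whenever $w$ vanishes near $\R^m\times0$. Then it equals $\int_{\R^m\times0}P$ for a differential polynomial $P$ of weight $m$.
\end{lem}

\begin{proof}
Replacing $w$ by $\rho(x/\epsilon)w$ does not change the value. Substitute $x=\epsilon x'$ in each integral. A term on $\R^m\times c$ with $r$ derivatives on $\rho$ becomes $\epsilon^{\dim c-r}$ times a smooth function of $\epsilon$. The value of the functional is the total coefficient of $\epsilon^0$. For this term, that coefficient involves $r-\dim c$ further derivatives of the data at $x=0$. Its weight is $(m+\dim c-r)+(r-\dim c)=m$.
\end{proof}

\section{Invariance and Cancellation}

Put $\Gamma=A-\Theta-\rank F\cdot E$, so that Theorem \ref{mt} says $\Gamma=0$. The aim of this section is to show that $\Gamma$ does not depend on $g$ or $h$.

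\subsection{Counting indices}

We use the indices $a,b$ for $y$ and $i,l$ for $x$. Coordinates on $\R^m\times C$ are {\em adapted} if $g_{ai}(y,0)=0$. This can be arranged near $\R^m\times0$ by a substitution $y\mapsto y+\sum x_iv_i(y)$. In adapted coordinates, $G=(g_{il}(y,0))$ is the metric of the normal fan, and $-2\II_{ab}$ is the part of $g_{ab}$ linear in $x$. A variation $\dot g$ is {\em normal} if $\dot g_{ab}=\dot g_{ai}=0$ at $x=0$.

\begin{lem}\label{inv}
Let $\cF$ be a local functional, where $w$ is either a normal variation or a section $\beta$ of ${\rm End}\,F$. Assume that

{\rm(a)} $\cF$ is invariant under changes of chart;

{\rm(b)} $\cF=0$ if $w$ vanishes near $\R^m\times0$;

{\rm(c)} $\cF=0$ if $g=dy_1^2+g'$ and $w=\psi(y_1)w'$, with $g',h,w'$ pulled back from $\R^{m-1}\times C$.

\noindent Then $\cF=\sum_q\int_{\R^m}\int^Bp_q\,\cR^q$, where in the two cases
\[
p_q=p(\II,\dots,\II,\dot\II)+p'(\II,\dots,\II;\dot G),\qquad\text{respectively}\qquad p_q=p'(\II,\dots,\II;\beta).
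\]
Here $p,p'$ are $(m-2q)$-linear forms on $V(C)$, symmetric in the arguments $\II$. They depend on the point only through $G$ and $h$, and $p'$ is linear in its additional argument.
\end{lem}

\begin{proof}
Apply Lemma \ref{loc} and integrate by parts in $y$. Then $P$ involves only the Taylor coefficients of $w$ in $x$, and not their $y$-derivatives. In each order, these coefficients are arbitrary compactly supported functions of $y$ with values in a fixed finite dimensional space of piecewise polynomial tensors. So $P$ is now uniquely determined by $\cF$, and (a) and (c) hold for $P$ pointwise.

Take adapted coordinates in which $y$ is a normal coordinate system for the stratum. At the origin, $P$ is an $O(m)$-invariant polynomial in the jets. By (c), it vanishes on jets in which some tangential index does not occur. So each monomial contains every tangential index. By reflection invariance it contains each one an even number of times. Hence it has at least $2m$ tangential indices.

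Consider a jet variable with $s$ derivatives in $y$ and $r$ derivatives in $x$. Its weight is $r+s$. The possibilities are as follows.
\[
\begin{array}{l|c|l}
\text{component}&\text{tangential indices}&\text{occurs only if}\\ \hline
g_{ab}&s+2&r\ge1\text{ or }s\ge2\\
\dot g_{ab}&s+2&r\ge1\\
g_{ai},\ \dot g_{ai}&s+1&r\ge1\\
g_{il},\ \dot g_{il},\ h,\ \beta&s&
\end{array}
\]
In each case the number of indices is at most twice the weight. Since $P$ has weight $m$, equality holds for every variable that occurs. This leaves $G,\dot G,h,\beta$ in weight $0$, the forms $\II,\dot\II$ in weight $1$, and $\cR$ in weight $2$.

Take the part of $P$ of degree $q$ in $\cR$. Expand $\II$ and $\dot\II$ in a basis of $V(C)$, and polarize. Algebraic curvature tensors are spanned by products of two symmetric tensors. So it suffices to determine the $O(m)$-invariant multilinear forms in $m$ symmetric tensors that vanish on tensors from a hyperplane.

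Evaluate such a form on $v_1\otimes v_1,\dots,v_m\otimes v_m$. The result is quadratic in each $v_a$ and vanishes when the $v_a$ are dependent. Hence it is divisible by $\det(v_1,\dots,v_m)$. The quotient is multilinear and changes sign under reflections. It therefore also vanishes on dependent vectors, and is a multiple of the determinant. Since $\det(v_1,\dots,v_m)^2$ is the top coefficient of $\prod v_a\otimes v_a$, the form is a multiple of the Berezin integral of the product.
\end{proof}

Let $T^j=\R^j/\Z^j$. A {\em model metric} on $T^j\times\Sigma C$ is a metric that is invariant under the exchange of the poles and equals
\begin{equation}\label{model}
G+\sum_{a=1}^j(1-f_a)^2dy_a^2,\qquad f_a\in V(C),
\end{equation}
near $T^j\times\{\text{poles}\}$. Here $G$ is a flat metric on $C$, and we use the central projection charts at the poles. Take the product with $q$ round copies of $S^2$, where $2q+j=m$. On the polar strata, $\II=\sum f_a\eps_a$ involves only the torus, and $\cR$ involves only the spheres. So only the term $p_q$ survives in Lemma \ref{inv}, and its integral evaluates $p$ and $p'$ on the $f_a$ and $\dot f_a$. Consequently, {\em $\cF$ vanishes identically if it vanishes on these products}, for all variations of $(G,f_a)$, respectively for all constant $h$ and $\beta$.

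\subsection{The Hermitian metric}

\begin{prop}\label{gb}
For a piecewise smooth section $\beta$ of ${\rm End}\,F$,
\[
\LIM\Trs(\beta e^{-t\Delta})=\sum_{\sigma\not\subset Y}\int\tr\beta\;d{\sf e}_\sigma .
\]
Moreover, $A-\Theta$ does not depend on $h$, and is unchanged by linear subdivision of $K$.
\end{prop}

\begin{proof}
On $\R^m\times C$, define the right side by the sums in (\ref{Theta}), with closed cells in place of simplices. The difference $\cF$ of the two sides is a local functional satisfying (a). It satisfies (c) because each side vanishes there: on the left, forms with and without $dy_1$ cancel.

We show $\cF=0$ by induction on $\dim C$, for all $m$. The complement of $\R^m\times0$ is covered by charts with smaller fans, so the induction hypothesis gives (b). For constant $h$ we have $\cF(g,h;\beta)=\cF(g,1;\tr\beta)$. It is thus enough to take the trivial line bundle and $\beta=1$ on $(S^2)^q\times T^j\times\Sigma C$. The left side is then the Euler characteristic of the pair, by the McKean--Singer formula. So is the right side. Indeed, by the Allendoerfer--Weil theorem and inclusion--exclusion, each open stratum outside $Y$ contributes its compactly supported Euler characteristic.

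Now vary $h$ and put $\beta=h^{-1}\dot h$. By (\ref{vf}),
\[
\dot A=\sum_{\sigma\not\subset Y}\Big(\int\tr\beta\;d{\sf e}_\sigma-(-1)^{\dim\sigma}\tr\beta(\hat\sigma)\Big)=\dot\Theta .
\]
Finally, apply the first formula to the pair $(\sigma,\pt\sigma)$, before and after subdivision. It shows that ${\sf e}_\sigma$ is the sum of the ${\sf e}_{\sigma'}$ over the new simplices interior to $\sigma$. So subdivision changes $\Theta$ by the negative of (\ref{subR}).
\end{proof}

\subsection{The Model Problem}

In this subsection $F$ is the trivial line bundle. We begin with a formula that trades a warped circle for a Witten deformation.

\begin{lem}\label{circle}
Let $\psi,f$ be piecewise smooth functions on a polyhedral manifold $Z$ with metrics $g,h$. Let $\Delta^s$ be the Laplacian of $Z\times T^1$ for the metric $g+e^{-2sf}dy^2$. Then
\[
\pt_s|_0\Trs(\psi e^{-t\Delta^s})=\vartheta(t)\,\pt_s|_0\Trs(\psi e^{-t\Delta_{sf}}),
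\]
where $\Delta_{sf}$ acts on $Z$ and $\vartheta(t)=\sum_{\eta\in2\pi\Z}e^{-t\eta^2}=(4\pi t)^{-1/2}+O(t^\infty)$.
\end{lem}

\begin{proof}
The form $e^{i\eta y}(\omega_0+dy\wedge\omega_1)$ has squared norm $\int_Z(e^{-sf}|\omega_0|^2+e^{sf}|\omega_1|^2)$. After removing these weights, the differential becomes
\[
\begin{pmatrix}d+\frac s2df\wedge&0\\ i\eta e^{sf}&-(d-\frac s2df\wedge)\end{pmatrix}.
\]
Its Laplacian is ${\rm diag}(\Delta_{sf/2},\Delta_{-sf/2})+\eta^2e^{2sf}$ plus a bounded off-diagonal operator of size $O(s)$. Apply Duhamel's formula. To first order, the off-diagonal term has no trace. The variation of $\eta^2e^{2sf}$ contributes equally to the two blocks, which have opposite parity. What remains is the derivative of $e^{-t\eta^2}\Trs\big(\psi e^{-t\Delta_{sf/2}}-\psi e^{-t\Delta_{-sf/2}}\big)$. Sum over $\eta$.
\end{proof}

From now on $h=1$. The first variation
\[
\dot\Gamma=\LIM\Trs(\alpha e^{-t\Delta})-\dot E
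\]
is a local functional of $w=\dot g$, by Theorem \ref{heat} and Lemma \ref{mulem}. It satisfies (a). The heat term satisfies (c) as before. By translation invariance, the value of $\dot E$ in (c) is $\int\psi$ times its value per unit length for $\psi=1$. That value is zero, since the integrands of $E$ vanish for every metric $dy_1^2+g'$. So $\dot\Gamma$ satisfies (c).

\begin{prop}\label{modelprop}
Suppose that $\dot\Gamma=0$ in all charts whose fan has dimension less than $\dim C$. Then $\Gamma$ is constant on the model metrics of $T^j\times\Sigma C$, for every $j\geq0$.
\end{prop}

\begin{proof}
The hypothesis gives (b), so Lemma \ref{inv} applies.

Let $j=0$. Along any family of metrics symmetric in the poles, $\dot\Gamma=2p'(\dot G)$. Consider the unit spheres of $ds^2+G$ as $G$ varies. The stratum of a cell $c\ne0$ is totally geodesic and has curvature $1$. It contributes $2\omega(c)\tau(C/c)$ to $E$ if $\dim c$ is even, and $0$ otherwise. The poles contribute $2\tau(C)$. So (\ref{tau}) says exactly that
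\begin{equation}\label{susp}
\Gamma(\Sigma C)=0
\end{equation}
for these metrics. Hence $p'=0$.

Let $j\ge1$. Then $\Gamma$ is a smooth function of $(G,f_1,\dots,f_j)$, symmetric in the $f_a$. By Lemma \ref{inv}, each pole contributes $p(f_1,\dots,f_{j-1},\ell)$ to its derivative in $f_j$ along $\ell$. Here $p$ is multilinear and symmetric in its first $j-1$ arguments, and we have absorbed a factorial into it. Equality of the mixed derivatives in $f_{j-1}$ and $f_j$ shows that $p$ is symmetric in all its arguments.

To compute $p$, extend $G$ and the $f_a$ from near the poles to $\Sigma C$. Consider the metrics $G+\sum r_a^2dy_a^2$ with
\[
r_a=1-s_af_a\quad(a<j),\qquad r_j=1-u\rho\ell,
\]
where $\rho$ is supported close to one pole. Then $p(f_1,\dots,f_{j-1},\ell)=\pt_{s_1}\cdots\pt_{s_{j-1}}\pt_u\Gamma$ at $s=0$, $u=0$. For a power series $\Psi(f)$, write $[\Psi]=(4\pi)^{-j/2}\pt_{f_1}\cdots\pt_{f_{j-1}}\Psi(0)$.

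{\em The term $A$.} For the variation in $u$ we have $\alpha=-\rho\ell(1-2N_j)$, where $N_j$ is the degree in $dy_j$. At $u=0$ the last circle is a Riemannian factor. Hence
\[
\Trs(\alpha e^{-t\Delta})=-2\vartheta(t)\Trs(\rho\ell e^{-t\Delta'}),
\]
with $\Delta'$ acting on $T^{j-1}\times\Sigma C$. We differentiate only once in each $s_a$, so we may replace $r_a$ by $e^{-s_af_a}$. Apply Lemma \ref{circle} to each remaining circle, and then (\ref{mu}). The contribution of $A$ is $[-2\mu_C(f;\ell)]$.

{\em The polar stratum.} Here $\cR=0$ and $\II=\sum_{a<j}s_af_a\eps_a+u\ell\eps_j$. The contribution to $E$ is $[\pt_\ell\Phi_C(f)]$.

{\em The other strata.} On $T^j\times c$ the volume density is $\prod r_a$, and
\[
\II=-\sum_a\frac{(dr_a)^\perp}{r_a}\eps_a,\qquad
\cR=-\sum_a\frac{{\rm Hess}\,r_a}{r_a}\eps_a-\sum_{a<b}\frac{\langle\nabla r_a,\nabla r_b\rangle}{r_ar_b}\eps_a\eps_b,
\]
with gradients and Hessians taken along $c$. The directions of $c$ enter the Berezin integral only through the Hessians. On the support of $\rho$, only $r_j$ has a nonzero Hessian. Since $\eps_j^2=0$, only the rays contribute.

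On the ray $e$, the Hessian supplies the factor $u(\rho\ell)''/2\pi$, whose integral is $-u\ell(e)/2\pi$. Each $\eps_a$ comes with $r_a^{-1}$, which cancels against the volume density. With ${\bf f}=(4\pi)^{-1/2}\sum_{a<j}s_af_a\eps_a$, the remaining factor is
\[
\Phi_{C/e}({\bf f}^e)\exp\Big(-\frac1{2\pi}\sum_{a<b<j}s_as_bf_a(e)f_b(e)\eps_a\eps_b\Big)=\Phi_{C/e}({\bf f}^e)\,e^{-{\bf f}(e)^2}.
\]
So the ray contributes $[-\pi^{-1/2}\ell(e)e^{-f(e)^2}\Phi_{C/e}(f^e)]$ to $E$.

Altogether,
\[
p(f_1,\dots,f_{j-1},\ell)=[W_C(f;\ell)-\pt_\ell\Phi_C(f)].
\]
By (\ref{Phi}), the series in brackets vanishes for $\ell=f$. Thus the symmetric form $p$ vanishes on the diagonal, and so $p=0$. Hence $\Gamma$ does not depend on the $f_a$. When all $f_a=0$ we may use a product metric, and then $\Gamma=0$ by (\ref{prod}).
\end{proof}

\subsection{The Riemannian metric}

\begin{theo}\label{indep}
For the trivial line bundle with $h=1$ on a polyhedral manifold, $\Gamma$ does not depend on $g$. If $M$ is stratified by the simplices of $K$, then for every $F$ the number $\Gamma$ depends on neither $g$ nor $h$.
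\end{theo}

\begin{proof}
We show that $\dot\Gamma=0$ on $\R^m\times C$ for all $m$, by induction on $\dim C$. By Proposition \ref{modelprop} and (\ref{prod}), $\Gamma$ is constant on the products of model metrics with $(S^2)^q$. By the observation after Lemma \ref{inv}, $\dot\Gamma=0$ for all normal variations.

Suppose next only that $\dot g_{ab}=0$ at $x=0$. The flow of a vector field $v=\rho(x)\sum x_iv_i^a(y)\pt_{y_a}$ preserves the polyhedral structure. So $\dot\Gamma$ vanishes on the Lie derivative $L_vg$. At $x=0$ we have $(L_vg)_{ab}=0$ and $(L_vg)_{ai}=\sum_bg_{ab}v_i^b$. Thus $\dot g-L_vg$ is normal for a suitable $v$, and again $\dot\Gamma=0$.

Finally, let $\dot g$ be arbitrary, with small support near a point of $\R^m\times0$, where $m\ge1$. Transplant $g+u\dot g$ to both polar strata of $S^m\times\Sigma C$, and extend it to a symmetric family $g_u$ that is constant in $u$ elsewhere. Let $\gamma_u$ be the metric induced on the polar strata. Fix a metric $g'$ on $\Sigma C$. Along the segment from $g_u$ to $\gamma_u+g'$, the metric on the polar strata does not change. By the previous paragraph, $\Gamma(g_u)=\Gamma(\gamma_u+g')$. This is independent of $u$, by (\ref{prod}) and the invariance of $A(S^m)$. The induction is complete.

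For the second statement, independence of $h$ is Proposition \ref{gb}. By a partition of unity, we may take $\dot g$ supported in the open star of a vertex. Choose $h$ parallel on the closed star. Then $\dot\Theta=0$, and $\dot A$ is $\rank F$ times its value for the trivial line bundle.
\end{proof}

\section{Cutting and Pasting}

It remains to show that the constant $\Gamma$ is zero. We prove a four term relation and use it to reduce to balls.

\subsection{A four term relation}

Let $M^{ij}=M_-^i\cup_HM_+^j$, for $i,j\in\{0,1\}$, be four polyhedral manifolds with a common collar $H\times[-2,2]$. Assume that the stratification, the triangulation and $Y,F,g,h$ are given on each $M_-^i$ and $M_+^j$, and are the same on the four collars. We take $H\times\{0,\pm1\}$ to be a subcomplex, and $Y$ to be a product on the collar. Write $\sum^\pm$ for $\sum_{i,j}(-1)^{i+j}$.

\begin{prop}\label{four}
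We have $\sum^\pm A(M^{ij})=0$ and $\sum^\pm\Gamma(M^{ij})=0$.
\end{prop}

\begin{proof}
The terms of $\Theta$ and $E$ cancel in pairs, so it suffices to treat $A$. In $M=M^{ij}$ put $U=M_-^i\cup H\times[0,1]$, $V=H\times[-1,0]\cup M_+^j$ and $W=U\cap V$. Consider the Mayer--Vietoris sequence
\[
0\to\Omega(M)\xrightarrow{\ \delta\ }\Omega(U)\oplus\Omega(V)\xrightarrow{\ \delta\ }\Omega(W)\to0 ,
\]
with absolute conditions on the new boundaries. Let $Q\in\{0,1,2\}$ number the three terms, and let $N$ be the total degree. For $\lambda\ge0$, give their sum the differential $d_\lambda=(-1)^Qd+\lambda\delta$. The Whitney forms give a finite dimensional subcomplex $\mathcal W_\lambda$, which we equip with the Reidemeister inner product. Filtering by $Q$ shows that its inclusion is a quasi-isomorphism for every $\lambda$.

The operator $D_\lambda-D_0=\lambda(\delta+\delta^*)$ is bounded and commutes with functions. So Lemma \ref{weyl} holds for $D_\lambda$, with the bound $O((1+r+\lambda)^n)$ in (i). Put $Z_N=\sum^\pm\Trs(Ne^{-t\Delta_\lambda})$, and define $Z_Q$ likewise. For $t\le1$, write $e^{-tx^2}=\varphi_t(x)+\psi_t(x)$, where $\hat\varphi_t$ is supported in a fixed small interval and $|\psi_t(x)|\le C_rt^r(1+|x|)^{-n-1}$ for every $r$. The contribution of $\varphi_t$ over $M_-^i$ does not depend on $j$, and its contribution over $M_+^j$ does not depend on $i$. Therefore
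\begin{equation}\label{small}
|Z_N|+|Z_Q|\le C_r\,t^r(1+\lambda)^{n+1}\qquad(t\le1).
\end{equation}
In particular the alternating sum of zeta functions is entire. So the alternating sum $a(\lambda)$ of the quantities $\log(\|\cdot\|_{RS}/\|\cdot\|_R)^2$ for the four complexes is defined. At $\lambda=0$ the terms from $U$, $V$ and $W$ cancel, and $a(0)=\sum^\pm A(M^{ij})$.

{\em The analytic part vanishes for $\lambda>0$.} A Lipschitz partition of unity subordinate to the interiors of $U$ and $V$ gives the usual homotopy $s$, with $s\delta+\delta s=1$. It is bounded and preserves the domains. Moreover $d_\lambda s+sd_\lambda=\lambda+R$, with $R$ bounded and independent of $\lambda$. Pairing with $\omega$ gives
\[
(\lambda-\|R\|)\|\omega\|\le\|s\|\big(\|d_\lambda\omega\|+\|d_\lambda^*\omega\|\big).
\]
Hence $\Delta_\lambda\ge c\lambda^2$ for large $\lambda$. Since $d_\lambda=\lambda^Qd_1\lambda^{-Q}$, the complex is acyclic for all $\lambda>0$. The analytic part of $a(\lambda)$ is thus $-\int_0^\infty Z_N\,dt/t$.

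Changing $\lambda$ is equivalent to changing the inner product, with $\alpha=2Q/\lambda$. The proof of (\ref{vf}) gives $\pt_\lambda Z_N=(2/\lambda)\,t\pt_tZ_Q$. As $Z_Q$ tends to zero at $t=0$ and at $t=\infty$, the integral does not depend on $\lambda$. Now let $\lambda\to\infty$. The part $t\le1/\lambda$ tends to zero by (\ref{small}). For $t\ge1/\lambda$, the spectral gap and the eigenvalue bound give $|Z_N|\le C\lambda^ne^{-c\lambda^2t/2}$, so this part also tends to zero. Hence the integral is zero.

{\em The combinatorial part vanishes for $\lambda>0$.} Filter $\mathcal W_\lambda$ by simplicial degree. The graded complex is an orthogonal sum of acyclic complexes, one for each simplex $\sigma\not\subset Y$. This summand is $F_{\hat\sigma}\to F_{\hat\sigma}^2\to F_{\hat\sigma}$ if $\sigma\subset W$, and $F_{\hat\sigma}\to F_{\hat\sigma}$ otherwise. The torsion of $\mathcal W_\lambda$ is the product of their torsions \cite{mi}. These cancel in the alternating sum.

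{\em The function $a$ is continuous at $0$.} Choose $b>0$ below the positive spectra of the four operators $\Delta_0$. For small $\lambda$, the spectral projection $\Pi_\lambda$ of $\Delta_\lambda$ for $[0,b)$ is norm continuous. It defines a quasi-isomorphism $\mathcal W_\lambda\to{\rm im}\,\Pi_\lambda$ of finite dimensional complexes. The ratio of the two metrics on $\det H$ is the product of two factors. One is the torsion of the mapping cone of this map, which is continuous because the cone is acyclic. The other is the regularized product over the eigenvalues greater than $b$. The alternating sum of its logarithms is continuous by dominated convergence. Indeed, for $t\ge1$ there is uniform exponential decay. For $t\le1$, the trace differs from $Z_N$ by finitely many terms that are continuous in $\lambda$ and analytic in $t$, and (\ref{small}) applies.

Thus $a(0)=\lim_{\lambda\to0}a(\lambda)=0$.
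\end{proof}

\subsection{Subdivision}

We prove Theorem \ref{mt} by induction on $n$, together with the following statement.

\medskip
\noindent$(S_n)$\quad{\em Let $\dim C=n$. If $\tilde C$ subdivides $C$, then $\Phi_{\tilde C}=\Phi_C$ on $V(C)$. If $C$ is the orthogonal product $\R_s\times C'$, then $\Phi_C(\xi s+f')=0$ for all $\xi\in\R$ and $f'\in V(C')$.}

\medskip
Both are trivial for $n=0$. Assume both in dimensions less than $n$.

\begin{lem}\label{subd}
The statement $(S_n)$ holds. On an $n$-dimensional polyhedral manifold, $E$ is unchanged when the stratification is refined.
\end{lem}

\begin{proof}
Let $E^+$ be the part of $E$ coming from strata of positive dimension. Let $S'$ be a stratum of the refinement, lying with codimension $r$ in an old stratum with normal fan $C$. The normal fan of $S'$ has a common subdivision with $\R^r\times C$. The values of its second fundamental form are sums of a linear function on $\R^r$ and an element of $V(C)$. If $\dim S'>0$, the induction hypothesis shows that the integrand is unchanged for $r=0$ and is zero for $r>0$. So $E^+$ is invariant under refinement. By (\ref{susp}), $2\tau(C)=A(\Sigma C)-E^+(\Sigma C)$. Hence $\tau(\tilde C)=\tau(C)$ when $\dim C=n$.

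Now let $C=\R\times C'$ have dimension $n$. Then $\Sigma C$ is the unit sphere $J$ of $\R^2\times C'$. Give $J$ the coarser stratification by the sets $\R^2\times c'$. It has no vertices, so $2\tau(C)=\Gamma(J)$. If $n=1$, this is $A(S^1)=0$.

If $n\ge2$, let $L=\{\sum x_i=1\}\subset C'$, a manifold of dimension $n-2$. Cut $J$ along $\sum x_i=|z|$, where $z\in\R^2$. The two pieces are $S^1\times\{\sum x_i\le1\}$ and $D^2\times L$. By Theorem \ref{indep}, we may use a metric that is a product near the cut. Apply Proposition \ref{four} to $J$, its mirror image, and the doubles of the two pieces. With $Z$ the double of $\{\sum x_i\le1\}$ along $L$, this gives
\[
2\Gamma(J)=\Gamma(S^1\times Z)+\Gamma(S^2\times L)=0+2\Gamma(L)=0 .
\]
Here we used (\ref{prod}), $A(S^1)=A(S^2)=0$, and the theorem in dimension $n-2$. Thus $\tau(\R\times C')=0$.

It remains to treat $W_C(uf;f)$ in (\ref{Phi}). Under subdivision, $\mu_C$ is unchanged. By induction, so are the terms of the old rays. A new ray lies inside a cell of dimension at least two. Its normal fan and $f^e$ therefore split off a line, and its term vanishes. For $C=\R\times C'$ and $f=\xi s+f'$, we have $\mu_C=0$ by Lemma \ref{mulem}. The terms of the rays $\pm\pt_s$ cancel each other. For a ray of $C'$, the normal fan and $f^e$ split off a line. This proves $(S_n)$. The argument for $E^+$ now applies to vertices as well.
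\end{proof}

\subsection{Proof of the Theorem}

\begin{proof}[Proof of Theorem \ref{mt}]
By Lemma \ref{subd}, we may stratify $M$ by the simplices of $K$. By Proposition \ref{gb}, Theorem \ref{indep} and Lemma \ref{subd}, $\Gamma$ is independent of the metrics and invariant under subdivision. So it is a PL invariant of $(M,Y,F)$.

Suppose $M=M_-\cup_HM_+$, where $H$ has a bicollar compatible with $Y$. Apply Proposition \ref{four} with $M_\pm^0=M_\pm$, and with the two halves of the collar as $M_\pm^1$. This gives
\begin{equation}\label{val}
\Gamma(M)=\Gamma(M_-)+\Gamma(M_+)-\Gamma(H\times I).
\end{equation}

Next, $\Gamma$ vanishes on the standard cubes, over which $F$ is trivial. The pair $(I^n,\emptyset)$ is PL homeomorphic to $\Sigma\R^n_+$. For $n\ge2$ the other standard cube is also homeomorphic to $\Sigma\R^n_+$, with $Y_C$ one facet. So (\ref{susp}) applies to both. For $n=1$, the determinant on $I$ equals $2$ for Dirichlet, Neumann and mixed conditions. Thus $A(I)=-\log2$ for every $Y$. It follows that $\tau(\R_+)=-\frac12\log2$ for either boundary condition, and $\Gamma(I,0)=0$.

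We now show, by induction on $m\le n$, that $\Gamma(Z\times I^{n-m})=0$ for every triangulated manifold pair $(Z,Y_Z)$ of dimension $m$ and every flat bundle. Here $Y=Y_Z\times I^{n-m}$. The case $m=0$ is that of a standard cube.

Let $x_v$ be the barycentric coordinates of $Z$. Cut $Z$ successively along the sets $x_v=c_v$, for small generic constants $c_v>0$. At each stage the pieces are complexes of convex cells, and the next cut misses their vertices. So the cut $H$ has a PL bicollar preserving the cells, and $H$ and the new pieces are again manifold pairs \cite{ros}. The last term in (\ref{val}) is $\Gamma(H\times I^{n-m+1})$, which vanishes by induction. The final pieces are
\[
Q_\sigma=\{x_v\ge c_v\text{ for }v\in\sigma,\ \ x_v\le c_v\text{ for }v\notin\sigma\},
\]
one for each simplex $\sigma$ of $Z$. Each $Q_\sigma$ is a cone neighborhood of $\hat\sigma$, and so is PL homeomorphic to a closed star. Therefore $Q_\sigma\times I^{n-m}$ is a standard cube and contributes zero. The case $m=n$ is the theorem.
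\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In (i) we have $\Theta=0$, and $\II=\cR=0$ on every stratum.

For (ii), first let $k=1$ and $f=\xi x$. Then $\Delta_f=-\pt_x^2+\xi^2$, with the condition $u'(0)+\xi u(0)=0$ on functions and the Dirichlet condition on $1$-forms. The classical kernels give the following supertrace density at $t=1$:
\[
\pi^{-1/2}e^{-x^2-\xi^2}+\xi e^{-2\xi x}\erfc(x-\xi)=-\tfrac12\pt_x\big(e^{-2\xi x}\erfc(x-\xi)\big).
\]
Its mass is $\nu(\xi)=\frac12(1+\erf\xi)$, and its first moment is $-\frac12\phi'(\xi)$. On $\R_+^k$ the density is a product, so $-2\mu_C(f;x_i)=\phi'(\xi_i)\prod_{l\ne i}\nu(\xi_l)$. Since $\nu'(\xi)=\pi^{-1/2}e^{-\xi^2}$, induction on $k$ shows that $W_C$ is the differential of the stated expression. For the constant term, apply (i) to $I^k$. The tensor product formula gives $A(I^k)=-k\log2$, so $\tau(\R_+^k)=-k2^{-k}\log2$, as required.

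In (iii), $\Sigma C$ is a lune of area $2\theta$. Its nonzero Neumann spectrum consists of its Dirichlet spectrum together with the numbers $l(l+1)$, $l\ge1$. The regularized product of the latter is $2\pi$. Hence $A(\Sigma C)=\log2\theta-\log2\pi$, and (\ref{tau}) gives the result.
\end{proof}

\end{document}
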